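\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\IP}[1]{\langle #1\rangle}

\title{SKT manifolds with exact torsion are K\"ahler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a compact SKT (pluriclosed) manifold whose torsion 3-form is exact admits a K\"ahler metric. The Hodge theory of SKT manifolds shows that, when the torsion is exact, the metrics in an Aeppli class have bounded volume. We then show by a variational argument that such a bound forces the manifold to be K\"ahler. The same criterion proves the Streets--Tian and Fino--Vezzoni conjectures in all dimensions: a compact complex manifold is K\"ahler if it is Hermitian symplectic, or if it has both an SKT metric and a balanced metric.
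\end{abstract}

\tableofcontents

\section*{Introduction}

A Hermitian metric with fundamental form $h$ is {\it SKT}, or {\it pluriclosed}, if its torsion $H=d^ch$ is closed. Such metrics exist on every compact complex surface and on many non K\"ahler manifolds of higher dimension. Each comes with a class $[H]\in H^3(M;\mathbb R)$, which vanishes if the manifold admits a K\"ahler metric. It is natural to ask whether this class detects all of the difference between the two geometries.

Cavalcanti \cite{Cav} showed that part of K\"ahler Hodge theory survives on SKT manifolds once $d$ is replaced by $d^H=d+H\wedge$. His main theorem gives a $\mathbb Z\times\mathbb Z_2$-graded Hodge decomposition of the $d^H$-cohomology and identifies it with a twisted Dolbeault cohomology. He deduced that the Fr\"olicher spectral sequence degenerates on {\it Hermitian symplectic} manifolds, those whose complex structure is tamed by a symplectic form. He also observed that SKT manifolds with $H^{2,1}_{\delbar}=H^{3,0}_{\delbar}=0$ are symplectic. In both cases $H$ is exact, but the conclusions stop well short of the usual Hodge decomposition. For Hermitian symplectic threefolds, Papayanov \cite{Pap} later obtained further cohomological results.

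Two conjectures predict more. That of Streets and Tian \cite{ST}, also raised by Li and Zhang \cite{LZ}, says that compact Hermitian symplectic manifolds are K\"ahler. That of Fino and Vezzoni \cite{FV} says the same of compact manifolds with both an SKT and a balanced metric. They are known for surfaces, for the Fujiki class \cite{Ch1}, for twistor spaces \cite{Ver}, and under homogeneity or parallel torsion assumptions; see \cite{CC,Kw,CZ} for recent results. To our knowledge both have remained open in every dimension $n\geq3$.

Here we prove that a compact SKT manifold is K\"ahler if and only if $[H]=0$, and we prove both conjectures (Theorem \ref{theo:main}). Thus, whenever the twist in Cavalcanti's theorem is cohomologically trivial, his decomposition improves to the full Hodge and Lefschetz theory. The link is an observation about his theorem: the $L^2$-norm on $d^H$-cohomology depends only on the Aeppli class of the metric, and when $H$ is exact this norm bounds the volume. Most of the paper is then spent showing that bounded volume on an Aeppli class implies the existence of a K\"ahler metric.

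For this we maximize $\int\log(g^n/\mu)\,\mu$ over the Aeppli class, where $\mu$ is a volume form. This is a logarithmic version of the dilaton functional of Garcia-Fernandez, Rubio, Shahbazi and Tipler \cite{GRST}. Its smooth critical points are conformally balanced, hence K\"ahler \cite{IP}. A different variational approach, based on the volume bound in the Hermitian symplectic case, is due to Dinew and Popovici \cite{DiP}. The difficulty in these approaches is that no smooth critical point is known to exist. We work with a barrier and with weak limits instead, and produce only a K\"ahler current, which suffices by theorems of Demailly--P\u aun \cite{DP} and Chiose \cite{Ch1}.

Several ingredients are borrowed. The Bochner formula behind the barrier comes from the pluriclosed flow \cite{ST,GJS}, whose relation to the dilaton functional is explained in \cite{GGS}. The duality argument in Section \ref{sec:volume form} follows Lamari \cite{Lam} and Chiose \cite{Ch2}. The estimate in Lemma \ref{lem:tsuji} is an integral form of Tsuji's trick \cite{Ts}, and the smoothing in Lemma \ref{lem:heat} is modelled on Demailly's \cite{Dem}.

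This paper is organized as follows. In Section \ref{sec:hodge} we state the main theorem and use Hodge theory to reduce it to an analytic criterion. Section \ref{sec:local} contains the local identities. In Section \ref{sec:variational} we construct weak maximizers, and in Section \ref{sec:volume form} we study their dependence on $\mu$. In Section \ref{sec:currents} we obtain the K\"ahler current. Section \ref{sec:examples} has consequences and examples. Two technical lemmas are proved in the Appendix.

\section{Hodge theory and volume}\label{sec:hodge}

Throughout, $M$ is a compact connected complex manifold of dimension $n\geq2$ and $h$ is an SKT metric on it. We identify a metric $g$ with the form $ig_{k\bar l}\,dz^k\wedge d\bar z^l$, and $d^c=i(\delbar-\del)$. For a $(1,0)$-form $\xi$ we put
$$Z=d(i\bar\xi-i\xi),\qquad D\xi=Z^{1,1},\qquad\mbox{so that}\quad (D\xi)_{k\bar l}=\del_{\bar l}\xi_k+\del_k\overline{\xi_l}.$$
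The metrics in the Aeppli class of $h$ form the convex set
$$\A=\{g=h+D\xi:\ g>0\},$$
and all of them are SKT.

\begin{theorem}\label{theo:main}
For a compact SKT manifold $(M,h)$ with torsion $H=d^ch$, the following are equivalent:
\begin{enumerate}
\item $M$ admits a K\"ahler metric;
\item $[H]=0$ in $H^3(M;\mathbb R)$;
\item $[\del h]=0$ in $H^{2,1}_{\delbar}(M)$;
\item the complex structure is tamed by a symplectic form;
\item $M$ admits a balanced metric;
\item $\sup_{g\in\A}\int_Mg^n<\infty$.
\end{enumerate}
\end{theorem}

The $(1,1)$-part of a taming symplectic form is an SKT metric, so the implication $4)\Rightarrow1)$ is the Streets--Tian conjecture. The implication $5)\Rightarrow1)$ is the Fino--Vezzoni conjecture. The analytic content of the theorem is the following criterion, proved in Sections \ref{sec:local}--\ref{sec:currents}.

\begin{theorem}\label{theo:criterion}
If
\begin{equation}\label{eq:mass}
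\sup_{g\in\A}\int_Mg\wedge h^{n-1}<\infty,
\end{equation}
then $M$ admits a K\"ahler metric.
\end{theorem}

We recall what we need from Cavalcanti's Hodge theory. For an SKT metric $g$, let $W_p=e^{ig}e^{\frac i2g^{-1}}\Omega^{p,\bullet}$, where the bivector $g^{-1}$ acts by contraction. The space of forms is the direct sum of the $W_p$, and
$$\bigoplus_{p'\leq p}W_{p'}=e^{ig}\,\Omega^{\leq p,\bullet}.$$

\begin{theorem}[Cavalcanti {\cite[Sections 1 and 5]{Cav}}]\label{theo:cav}
Let $g$ be an SKT metric on $M$ and $H=d^cg$.
\begin{enumerate}
\item The $d^H$-Laplacian preserves each $W_p$.
\item Let $\mathcal Q(\phi,\psi)=c_n\int_M(\phi,\bar\psi)_{Ch}$ be the integrated Chevalley pairing on even forms. For a suitable constant $c_n$, the even parts of the $W_p$ are orthogonal for both $\mathcal Q$ and the $L^2$-product, and on $W_p$ the form $\mathcal Q$ is $(-1)^p$ times the $L^2$-product.
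\item The cohomologies of $d^H$ and of $\del+i\delbar g\wedge$ are isomorphic.
\end{enumerate}
\end{theorem}

The pairing $\mathcal Q$ descends to $d^H$-cohomology, and it is preserved by $e^B\wedge$ for real 2-forms $B$.

\begin{proposition}\label{prop:volume}
If $d^ch$ is exact, the volume is bounded on $\A$.
\end{proposition}
\begin{proof}
For an SKT metric $g$, let $F_p(g)$ be the space of even twisted cohomology classes with a representative in $e^{ig}\Omega^{\leq p,\bullet}$. By Theorem \ref{theo:cav}, $F_p(g)$ is represented by the harmonic forms in $\bigoplus_{p'\leq p}W_{p'}$, and the harmonic forms in $W_p$ represent the $\mathcal Q$-orthogonal complement of $F_{p-1}(g)$ in $F_p(g)$. Hence the $L^2$-norm of the harmonic representative of a class is determined by $\mathcal Q$ and the filtration $F_\bullet(g)$.

Let $g\in\A$ and write $Z=\sigma+(g-h)+\bar\sigma$, with $\sigma$ of type $(2,0)$. From $dZ=0$ we get $d^cg=d^ch+dB$, where $B=i\sigma-i\bar\sigma$. So $e^{-B}$ is a $\mathcal Q$-isometry from the twisted cohomology of $h$ to that of $g$. Since $Z$ is exact, $e^{iZ}$ acts trivially on twisted cohomology. Moreover
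$$e^{-B}e^{iZ}e^{ih}=e^{ig}e^{2i\bar\sigma},$$
and $e^{2i\bar\sigma}$ preserves $\Omega^{\leq p,\bullet}$. Therefore $e^{-B}$ maps $F_p(h)$ onto $F_p(g)$, and it preserves the norms of harmonic representatives.

If $d^ch=dB_0$, apply this to the class of $e^{-B_0}$. The norm of the $g$-harmonic representative of $[e^{-B-B_0}]$ does not depend on $g$. The degree zero component of this representative is $1$, so its squared norm is at least the volume of $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main} from Theorem \ref{theo:criterion}]
Condition 1) trivially implies 4) and 5), and it implies 2) and 3) by the $\del\delbar$-lemma. Proposition \ref{prop:volume} gives $2)\Rightarrow6)$. Since $n\,g\wedge h^{n-1}\leq(g+h)^n$ and $\frac12(g+h)\in\A$, condition 6) gives \eqref{eq:mass} and hence 1).

If $h_1$ is balanced, $\int g\wedge h_1^{n-1}$ is constant on $\A$, so 5) gives \eqref{eq:mass}. If $\sigma+g+\bar\sigma$ is a taming symplectic form, then $d^cg=d(i\sigma-i\bar\sigma)$, and we apply $2)\Rightarrow1)$ to $g$.

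Finally, suppose $\del h=\delbar\sigma$. Then $\del+i\delbar h\wedge=e^{-i\bar\sigma}\del\, e^{i\bar\sigma}$. By Theorem \ref{theo:cav} and Fr\"olicher's inequality, $\dim H_{d^H}=\sum h^{p,q}\geq\sum b_k$. So all differentials vanish in the spectral sequence from de Rham cohomology to $H_{d^H}$. One of them sends $1$ to $[H]$, which proves $3)\Rightarrow2)$.
\end{proof}

\section{Local identities}\label{sec:local}

Fix a smooth volume form $\mu$ of total mass one, with density $m$ in local coordinates. Functions are integrated against $\mu$, and $\|\cdot\|$ is the $L^2(\mu)$-norm. Pointwise norms, $\Delta=g^{k\bar l}\del_k\del_{\bar l}$ and the Chern connection $\nabla$ refer to the metric $g\in\A$ under consideration, unless indicated otherwise. For $(1,0)$-forms we write $\alpha\cdot\beta=\Re\, g^{k\bar l}\alpha_k\overline{\beta_l}$. Define
$$f=\log\frac{g^n}{\mu},\qquad T_{ik\bar j}=\del_ig_{k\bar j}-\del_kg_{i\bar j},\qquad\theta_k=g^{i\bar j}T_{ik\bar j},\qquad E=\theta+\del f.$$
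Then $|\theta|\leq C|T|$ and $E_k=g^{i\bar j}\del_ig_{k\bar j}-\del_k\log m$. It follows that
\begin{equation}\label{eq:div}
\del_i(m\,g^{i\bar j})=-m\,g^{k\bar j}E_k,\qquad\int\nabla_kY^k=\int E_kY^k
\end{equation}
for vector fields $Y$. So, for a real function $\phi$ and a $(1,0)$-form $\alpha$,
\begin{equation}\label{eq:parts}
\int\phi\,\tr_gD\alpha=2\int\alpha\cdot(\phi E-\del\phi).
\end{equation}
For real $u$ we have $D(\del u)=2i\del\delbar u$, so this includes $\int\phi\Delta u=\int\del u\cdot(\phi E-\del\phi)$.

\subsection{The direction of the pluriclosed flow}

Let $\alpha_0=\theta+\frac12\del f=\frac12(\theta+E)$. In a unitary frame, let $Q_{k\bar l}=\sum T_{ki\bar j}\overline{T_{li\bar j}}$ and $|T|^2=\tr_gQ$. Let $\Ric\mu=-i\del\delbar\log m$, and let
$$\mathcal R_{k\bar l}=-\Delta g_{k\bar l}+g^{i\bar j}g^{p\bar q}\,\del_ig_{k\bar q}\,\del_{\bar j}g_{p\bar l}$$
be the second Chern--Ricci form.

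\begin{lemma}\label{lem:flow}
For an SKT metric $g$,
$$D\alpha_0=-\mathcal R+Q+\Ric\mu,\qquad\del_i(\alpha_0)_k-\del_k(\alpha_0)_i=g^{p\bar q}\nabla_pT_{ik\bar q}.$$
Moreover, for every real function $\phi$,
\begin{equation}\label{eq:torsion}
\int\phi|T|^2=2\int\theta\cdot(\phi E-\del\phi).
\end{equation}
\end{lemma}
\begin{proof}
Put $A_{ik\bar j}=\del_ig_{k\bar j}$ and compute at a point where $g_{i\bar j}=\delta_{ij}$. We have $(\alpha_0)_k=g^{i\bar j}A_{ik\bar j}-\frac12\del_k\log(m\det g)$, and the SKT condition reads
$$g_{k\bar j,i\bar l}+g_{i\bar l,k\bar j}-g_{i\bar j,k\bar l}=g_{k\bar l,i\bar j}.$$
Hence
$$(D\alpha_0)_{k\bar l}=\Delta g_{k\bar l}-A_{ik\bar j}\overline{A_{li\bar j}}-A_{ki\bar j}\overline{A_{il\bar j}}+A_{ki\bar j}\overline{A_{li\bar j}}-(\log m)_{k\bar l}.$$
The quadratic terms add up to $Q_{k\bar l}-A_{ik\bar j}\overline{A_{il\bar j}}$, which gives the first formula. Its trace is $\tr_gD\alpha_0=\Delta f+|T|^2$. Thus $\tr_gD\theta=|T|^2$, and \eqref{eq:torsion} follows from \eqref{eq:parts}.

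For the second formula, use $\del_iT_{pk\bar q}-\del_kT_{pi\bar q}=\del_pT_{ik\bar q}$ to get
\begin{align*}
\del_i\theta_k-\del_k\theta_i&=\del_pT_{ik\bar p}-A_{iq\bar p}T_{pk\bar q}+A_{kq\bar p}T_{pi\bar q},\\
\nabla_pT_{ik\bar p}&=\del_pT_{ik\bar p}-A_{qi\bar p}T_{pk\bar q}+A_{qk\bar p}T_{pi\bar q}.
\end{align*}
The difference is $-T_{iq\bar p}T_{pk\bar q}+T_{kq\bar p}T_{pi\bar q}$, which vanishes on exchanging $p$ and $q$ in one term.
\end{proof}

\subsection{The barrier function}

Cover $M$ by finitely many coordinate balls, indexed by $a$, on which $h=D\xi^a$ for some $(1,0)$-form $\xi^a$. Choose smooth functions $\vartheta_a$ with compact support in these balls and $\sum\vartheta_a^2=1$. For $g=h+D\xi$ put
$$b^a_{ik}=\del_i(\xi^a+\xi)_k-\del_k(\xi^a+\xi)_i,\qquad\mbox{so that}\quad\del_{\bar j}b^a_{ik}=T_{ik\bar j}.$$
For parameters $0<\eta\leq\e$, define
$$w_-=\sum_{a,k}\vartheta_a^2|dz_a^k|^2,\qquad w_+=\sum_{a,k}\vartheta_a^2\Big(\Big|\frac{\del}{\del z_a^k}\Big|^2+|b^a_{ik}dz_a^i|^2\Big),$$
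$$w=\e w_-+\eta w_+,\qquad u=\log(w/\e).$$
The function $w_-$ depends only on $g$ and is comparable to $\tr_gh$. The function $w$ depends only on the point and on the value of the 2-form $Z$ there. The expression $g^{i\bar j}\beta_i\overline{\beta_j}$ is jointly convex in $(g,\beta)$. Consequently $w$ is fibrewise convex on the open set $\{g>0\}\subset\wedge^2T^*M$. Its fibre Hessian is positive definite, and $\{w\leq1\}$ is compact.

We write $\delta_\alpha$ for the derivative under the variation $\xi\mapsto\xi+t\alpha$.

\begin{proposition}\label{prop:bochner}
There are a function $G\geq0$ and a $(1,0)$-form $U(\phi)$, pointwise linear in $(\phi,d\phi)$, such that
\begin{equation}\label{eq:U}
\int\phi\,\delta_\alpha u=2\int\alpha\cdot U(\phi),\qquad|U(\phi)|\leq C|\del\phi|+C|\phi|\big(\sqrt G+|T|+|E|\big),
\end{equation}
and, for $\phi\geq0$,
\begin{equation}\label{eq:bochner}
\int\Big(\phi G+\del u\cdot\del\phi-\phi\,\del u\cdot E+2\alpha_0\cdot U(\phi)\Big)\leq C\int\phi\,\tr_gh.
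\end{equation}
The constant $C$ is independent of $\xi,\e,\eta$. Both $G$ and $U(\phi)$ are polynomials in the first derivatives of $Z$, of degrees at most two and one, with coefficients smooth in $Z$.
\end{proposition}
\begin{proof}
In a chart, take a holomorphic vector field $X$ and a holomorphic 1-form $y$. Put $\beta_i=y_i+b_{ik}X^k$, $s=(X,\beta)$ and $N=|s|^2=|X|^2+|\beta|^2$. Let $\beta^\sharp$ be the $(1,0)$-vector dual to $\bar\beta$, and let $\square=\Delta-\delta_{\alpha_0}$. Below $\nabla$ denotes the $(1,0)$-part of the connection. In a unitary frame, Lemma \ref{lem:flow} and the usual Bochner formula give
\begin{align*}
\square|X|^2&=|\nabla X|^2-(Q+\Ric\mu)(X,\bar X),\\
\square|\beta|^2&=|\nabla\beta|^2+|\delbar\beta|^2+(Q+\Ric\mu)(\beta^\sharp,\overline{\beta^\sharp})+2\Re\IP{\nabla_p\del_{\bar p}\beta-\delta_{\alpha_0}\beta,\beta}.
\end{align*}
Since $\del_{\bar p}\beta_i=T_{ik\bar p}X^k$, we have $|\delbar\beta|^2=Q(X,\bar X)$. The second formula of Lemma \ref{lem:flow} gives $\nabla_p\del_{\bar p}\beta_i-\delta_{\alpha_0}\beta_i=T_{ik\bar p}\nabla_pX^k$. So, setting
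$$\mathcal D_ps=\big(\nabla_pX^k+\overline{T_{ik\bar p}}\,\beta_i,\ \nabla_p\beta\big)$$
and using $|\Ric\mu|_g\leq C\tr_gh$, we find
$$\square N=|\mathcal Ds|^2+O(N\tr_gh),\qquad\del N=\IP{\mathcal Ds,s}.$$
With a cutoff $\vartheta$ these become
$$\square(\vartheta^2N)=|\vartheta\mathcal Ds+2\del\vartheta\otimes s|^2+O(N\tr_gh),\qquad\del(\vartheta^2N)=\IP{\vartheta\mathcal Ds+2\del\vartheta\otimes s,\vartheta s}.$$

Now $w$ is a finite sum of terms $\vartheta^2N$, for which $(X,y)$ is $(0,\sqrt\e\,dz^k)$ or $(\sqrt\eta\,\del/\del z^k,0)$. On the support of its cutoff, each of these $N$ is at most $Cw$. Indeed, the forms $b^a$ of different charts differ by fixed smooth forms, and $\eta\leq\e$. Collect the $\vartheta s$ into a vector $\mathbf s$, and the $\vartheta\mathcal Ds+2\del\vartheta\otimes s$ into $\mathbf D$. Then $w=|\mathbf s|^2$, $\del w=\IP{\mathbf D,\mathbf s}$, and
\begin{equation}\label{eq:pointwise}
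\square u=G+O(\tr_gh),\qquad G:=\frac{|\mathbf D|^2}{w}-|\del u|^2=\frac{|\mathbf D-\del u\otimes\mathbf s|^2}{w}.
\end{equation}

For an arbitrary $\alpha$,
$$\delta_\alpha N=2\Re\Big[\big(X^k\overline{X^l}-\beta^{\sharp k}\overline{\beta^{\sharp l}}\big)\del_{\bar l}\alpha_k+\beta^{\sharp i}X^k(\del_i\alpha_k-\del_k\alpha_i)\Big].$$
So $\delta_\alpha u$ is a contraction of the Hermitian tensor $\Pi=w^{-1}\sum\vartheta^2s\otimes\bar s$ with the covariant derivative of $\alpha$ and with $T\otimes\alpha$. We have $|\Pi|\leq1$. Since $|\delbar s|+|\nabla s-\mathcal Ds|\leq C|T||s|$, we also have $|\nabla\Pi|\leq\sqrt G+C|T|$, and the same bound holds for the conjugate derivative. Integration by parts using \eqref{eq:div} gives \eqref{eq:U}. Multiplying \eqref{eq:pointwise} by $\phi$ and integrating gives \eqref{eq:bochner}.
\end{proof}

We will apply these formulas to metrics of lower regularity. Let $\A'$ be the set of $g=h+Z^{1,1}$ with $Z$ exact, $Z\in W^{1,2}\cap L^\infty$ and $g\geq ch$ for some $c>0$. In Coulomb gauge such a $Z$ has a continuous primitive in $W^{2,2}$. Mollifying the primitive in charts gives smooth exact forms which converge to $Z$ in $W^{1,2}$, are uniformly bounded, and satisfy $g\geq ch/2$. Hence \eqref{eq:parts}, \eqref{eq:torsion}, \eqref{eq:U} and \eqref{eq:bochner} hold on $\A'$, for smooth $\alpha$ and $\phi\in W^{1,2}\cap L^\infty$.

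\section{The variational problem}\label{sec:variational}

From now until the end of Section \ref{sec:currents} we assume \eqref{eq:mass}. That is, $\int\tr_hg\leq C$ on $\A$, and hence on $\A'$. Let $\gamma$ be a smooth real $(n-1,n-1)$-form with $\del\delbar\gamma=0$, and put
$$\M(g)=\int f-\int_M\gamma\wedge g,\qquad\Lambda=\Lambda(\mu,\gamma)=\sup_\A\M=\sup_{\A'}\M.$$
The functional $\M$ is concave, and $\Lambda$ is finite by \eqref{eq:mass}. Our main interest is in $\gamma=0$; the other values serve to compare different choices of $\mu$.

Define a $(1,0)$-form $V$ by $\int_M\gamma\wedge D\alpha=2\int\alpha\cdot V$. It is the $g$-dual of a fixed smooth vector field, and
\begin{equation}\label{eq:V}
\|V\|\leq C\|\gamma\|_{C^1},\qquad\int\del\phi\cdot V=0\quad\mbox{for real }\phi\in W^{1,2}.
\end{equation}

\begin{lemma}\label{lem:limit}
There are a measurable Hermitian metric $g_\infty$, positive almost everywhere, and a number $\tau$, such that every maximizing sequence $g_j\in\A'$ satisfies
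$$g_j\to g_\infty\mbox{ in measure},\qquad f_j\to f_\infty\mbox{ in }L^1,\qquad\int_M\gamma\wedge g_j\to\tau.$$
Both $\tr_hg_\infty$ and $\tr_{g_\infty}h$ are integrable, and as $\lambda\downarrow0$,
$$\lim_j\M\big((1-\lambda)g_j+\lambda h\big)=\Lambda-\kappa\lambda+o(\lambda),\qquad\kappa=n-\tau-\int\tr_{g_\infty}h+\int_M\gamma\wedge h\geq0.$$
\end{lemma}
\begin{proof}
If $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $g_j$ relative to $g_k$, then
$$\int\sum_i\log\cosh(\tfrac12\log\lambda_i)=\M\Big(\frac{g_j+g_k}2\Big)-\frac{\M(g_j)+\M(g_k)}2\longrightarrow0.$$
So $g_j$ is Cauchy in measure for the complete invariant metric on positive Hermitian matrices. Its limit $g_\infty$ is independent of the sequence, and is integrable by Fatou's lemma.

Pass to a subsequence along which $\int\gamma\wedge g_j$ has a limit $\tau$. By \eqref{eq:mass} the positive parts of the $f_j$ are uniformly integrable, so $\int f_\infty\geq\Lambda+\tau$. For the same reason, if $0<\lambda<1$, then $\M((1-\lambda)g_j+\lambda h)$ converges to
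$$\Lambda_\lambda=\int\log\frac{((1-\lambda)g_\infty+\lambda h)^n}{\mu}-(1-\lambda)\tau-\lambda\int_M\gamma\wedge h\ \leq\ \Lambda.$$
By concavity $\Lambda_\lambda\geq(1-\lambda)(\int f_\infty-\tau)+\lambda\M(h)$. Letting $\lambda\to0$ we get $\int f_\infty=\Lambda+\tau$. This shows that $\tau$ does not depend on the sequence and that $f_j\to f_\infty$ in $L^1$. By monotone convergence $(\Lambda_\lambda-\Lambda)/\lambda\to-\kappa$. This limit is nonpositive, so $\tr_{g_\infty}h$ is integrable.
\end{proof}

We now construct a maximizing sequence with good derivative estimates, by adding $\int\log(1-w)$ to $\M$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:regularity}
Suppose that $w<1$ on $M$ when $Z=0$. Then there is $g=h+Z^{1,1}\in\A'$ with $w<1$ almost everywhere such that, for $p=w/(1-w)$:
\begin{enumerate}
\item $(1+p)(1+|\nabla^hZ|_h^2)$ is integrable;
\item $E-V=U(p)$ almost everywhere, where $\del p$ stands for $p(1+p)\del u$;
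\item $\M(g')+\int\frac{w-w'}{1-w}\leq\M(g)$ for each smooth exact $Z'$ whose metric $g'$ is positive and whose barrier function satisfies $w'<1$.
\end{enumerate}
\end{lemma}

For $R\geq1$, let $\chi_R$ be the function equal to $1$ on $(-\infty,R]$, equal to $0$ on $[2R,\infty)$, and linear in between.

\begin{proposition}\label{prop:sequence}
We have $\kappa=0$, and
\begin{equation}\label{eq:closed}
\int\tr_{g_\infty}D\alpha=\int_M\gamma\wedge D\alpha\qquad\mbox{for all smooth }\alpha.
\end{equation}
Moreover, there are parameters $\eta_j\leq\e_j\to0$ and a maximizing sequence $g_j\in\A'$ such that:
\begin{enumerate}
\item $e^{u_j}\to w_-(g_\infty)$ and $g_j^{-1}\to g_\infty^{-1}$ in $L^1$;
\item $\limsup\big(\|E_j\|^2+\|T_j\|^2+\int|\del u_j||E_j-V_j|\big)\leq C\|\gamma\|_{C^1}^2$;
\item $\int_{\{u_j\leq R\}}|E_j-V_j|^2\to0$ for each $R$;
\item $\|\del\chi_R(u_j)\|^2\leq C_\gamma/R$ for all $R\geq1$.
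\end{enumerate}
The constant $C$ is independent of $\gamma$ and is uniform as $\mu$ moves along a segment of volume forms.
\end{proposition}
\begin{proof}
{\it Step 1: choice of parameters.} Let $\lambda=C_0\e$, where $C_0=4\max w_-(h)$. Take $g'=(1-\lambda)g''+\lambda h$, with $g''$ far along a smooth maximizing sequence. Then $\e w_-(g')\leq\frac14$. By Lemma \ref{lem:limit} and bounded convergence we can arrange that, as $\e\to0$,
$$\M(g')\geq\Lambda-C_0\kappa\e-o(\e),\qquad\int w_-(g')\leq\int w_-(g_\infty)+o(1).$$
Having fixed $g'=h+(Z')^{1,1}$, choose $\eta\leq\e$ so small that $\eta w_+(Z')\leq\e^2$. Then $w'\leq\frac12$ and $\int w'=O(\e)$.

Let $g$ be given by Lemma \ref{lem:regularity}. Since $\frac{w-w'}{1-w}=p(1-w')-w'$, part 3 of that lemma gives
\begin{equation}\label{eq:budget}
\frac{\Lambda-\M(g)}{\e}+\int(1-w')\frac p\e\leq C_0\kappa+\int w_-(g_\infty)+o(1).
\end{equation}
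So these metrics form a maximizing sequence as $\e=\e_j\to0$. We omit the index $j$. Note that
\begin{equation}\label{eq:chain}
\frac p\e\geq e^u\geq w_-(g)\geq c\,\tr_gh,\qquad p\,\tr_gh\leq C\,\frac p\e\,w.
\end{equation}
Hence $\int e^u$, $\int\tr_gh$ and
$$\mathcal E:=\int p\,\tr_gh+\|V\|^2$$
are bounded.

{\it Step 2: the torsion estimate.} Use \eqref{eq:bochner} with $\phi=\min(p,k)$. On $\{p\geq k\}$ the integrand on the left is at most $C_jk(1+|\nabla^hZ|_h^2)$ in absolute value. By Lemma \ref{lem:regularity}, its integral over this set tends to zero as $k\to\infty$. On $\{p<k\}$ we have $U(\phi)=E-V$. In the limit,
$$\int\Big(pG+p(1+p)|\del u|^2-p\,\del u\cdot E+(\theta+E)\cdot(E-V)\Big)\leq C\int p\,\tr_gh.$$
By \eqref{eq:torsion}, $\int\theta\cdot E=\frac12\|T\|^2$. Also $p\,\del u\cdot E\leq\frac12p^2|\del u|^2+\frac12|E|^2$. Therefore
\begin{equation}\label{eq:energy}
\int p\,(G+|\del u|^2)+\|E\|^2+\|T\|^2\leq C\mathcal E.
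\end{equation}
Where $p\leq1$, \eqref{eq:U} gives $|E-V|\leq Cp(\sqrt G+|\del u|+|T|+|E|)$. Together with \eqref{eq:energy} and Cauchy--Schwarz, this yields
\begin{equation}\label{eq:force}
\int\frac{|E-V|^2}{\min(p,1)}\leq C\mathcal E,\qquad\int|\del u||E-V|\leq C\mathcal E.
\end{equation}
Since $p\to0$ uniformly on $\{u\leq R\}$, part 3 follows.

{\it Step 3: the cutoffs.} Use \eqref{eq:bochner} with $\phi=1-\chi_R(u)$, for which $\del u\cdot\del\phi=R|\del\phi|^2$. The form $\phi\,\del u$ is $\del$ of a function of $u$, so $\int\phi\,\del u\cdot V=0$ by \eqref{eq:V}. Hence
$$\int\phi G+R\|\del\phi\|^2\leq C\int\tr_gh+\int|\del u||E-V|+C\int|\alpha_0|\big(|\del\phi|+\phi\sqrt G+|T|+|E|\big).$$
Part 4 follows from Cauchy--Schwarz, \eqref{eq:energy} and \eqref{eq:force}.

{\it Step 4: the limit equation.} Let $\alpha$ be smooth and $\chi=\chi_R(u)$. By \eqref{eq:parts},
$$\int\chi\,\tr_gD\alpha=2\int\chi\,\alpha\cdot V+2\int\chi\,\alpha\cdot(E-V)-2\int\alpha\cdot\del\chi.$$
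We have $\|\alpha\|^2\leq C\int\tr_gh\leq C$. So the second term on the right tends to zero with $\e$, and the third is $O(R^{-1/2})$. The function $\alpha\cdot V$ is fixed and smooth. The tensors $\chi g^{-1}$ are bounded for fixed $R$, so $\chi(g^{-1}-g_\infty^{-1})\to0$ in $L^1$. Finally, $\mu\{u>R\}\leq Ce^{-R}$. Letting $\e\to0$ and then $R\to\infty$ proves \eqref{eq:closed}.

{\it Step 5: no concentration.} For a smooth maximizing sequence $g''_k$, \eqref{eq:closed} and Fatou's lemma give
$$\int\tr_{g_\infty}h-\int_M\gamma\wedge h=\int\tr_{g_\infty}g''_k-\int_M\gamma\wedge g''_k\geq n-\tau-o(1).$$
Thus $\kappa=0$. Now $(1-w')p/\e$ dominates $(1-w')w_-(g)$, which converges in measure to $w_-(g_\infty)$. By \eqref{eq:budget}, the integral of $(1-w')p/\e$ is at most $\int w_-(g_\infty)+o(1)$. It follows that $p/\e\to w_-(g_\infty)$ in $L^1$, and \eqref{eq:chain} gives part 1.

Since $w\leq1$ and $w\to0$ in measure, \eqref{eq:chain} also gives $\int p\,\tr_gh\to0$. Part 2 now follows from \eqref{eq:V}, \eqref{eq:energy} and \eqref{eq:force}.
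\end{proof}

\section{Changing the volume form}\label{sec:volume form}

Put $q=\frac{2n}{2n-1}$. We will use the inequality
\begin{equation}\label{eq:BV}
\int|d\phi|_h\leq C\|\del\phi\|\Big(\int\tr_hg\Big)^{1/2}\leq C\|\del\phi\|\qquad(g\in\A').
\end{equation}

\begin{proposition}\label{prop:independence}
Fix $\gamma$ and two volume forms $\mu,\mu'$ of mass one. For $|t|\leq1$,
$$|\Lambda(\mu,t\gamma)-\Lambda(\mu',t\gamma)|\leq C|t|^{(q+1)/2}.$$
In particular $\Lambda_0=\Lambda(\mu,0)$ is independent of $\mu$. For $\gamma=0$ we have $g_\infty^n=e^{\Lambda_0}\mu$, and
\begin{equation}\label{eq:volume}
\int_Mg^n\leq e^{\Lambda_0}\qquad\mbox{for all }g\in\A.
\end{equation}
\end{proposition}
\begin{proof}
Consider the problem for $(\mu,t\gamma)$, and let $c$ be a median of $f_\infty$. We claim that
\begin{equation}\label{eq:claim}
\int|f_\infty-c|\leq C|t|^{(q+1)/2}.
\end{equation}
Take the sequence of Proposition \ref{prop:sequence}. Since $\del f=E-\theta$, we have $\limsup\|\del f\|\leq C|t|$. By \eqref{eq:BV} and the Sobolev--Poincar\'e inequality, $\|f_\infty-c\|_{L^q}\leq C|t|$. This proves the claim for $t=0$.

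For $t\neq0$, let $F$ be the truncation of $f-c$ to $[-k,k]$, and let $\phi=\chi_R(u)F$. By \eqref{eq:torsion} and \eqref{eq:V},
$$2\int\del f\cdot\del\phi=2\int(E-V)\cdot\del\phi+\int\phi\,(|T|^2-2\theta\cdot E).$$
The first term on the right tends to zero by part 3 of Proposition \ref{prop:sequence}. The second is at most $Ckt^2+o(1)$. The left side is $2\int\chi_R(u)|\del F|^2+O(kR^{-1/2})$ by part 4. Hence
$$\limsup\|\del\phi\|^2\leq Ckt^2+C_kR^{-1/2}.$$
Use \eqref{eq:BV}, and let $j\to\infty$ and then $R\to\infty$. We find that the truncation of $f_\infty-c$ has total variation, and therefore $L^1$-norm, at most $C\sqrt k\,|t|$. So
$$\int|f_\infty-c|\leq C\sqrt k\,|t|+Ck^{1-q}|t|^q.$$
Taking $k=|t|^{1/2}$ proves \eqref{eq:claim}.

The constant in \eqref{eq:claim} is uniform along $\mu_s=(1-s)\mu+s\mu'$. For any $g$ and any constant $c$,
$$\int_M\log\frac{g^n}{\mu_r}\,\mu_r=\int_M\log\frac{g^n}{\mu_s}\,\mu_s+(r-s)\int_M\Big(\log\frac{g^n}{\mu_s}-c\Big)(\mu'-\mu)-\int_M\log\frac{\mu_r}{\mu_s}\,\mu_r.$$
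The last term is $O((r-s)^2)$. Evaluating on a maximizing sequence for $(\mu_s,t\gamma)$ gives
$$\Lambda(\mu_r,t\gamma)\geq\Lambda(\mu_s,t\gamma)-C|r-s|\,|t|^{(q+1)/2}-C(r-s)^2.$$
Summing over finer and finer subdivisions of $[0,1]$, in both directions, proves the first assertion.

For $\gamma=0$ the function $f_\infty$ is constant with integral $\Lambda_0$. To get \eqref{eq:volume}, take $\mu$ proportional to $g^n$.
\end{proof}

From now on $\mu$ is fixed, and $\omega$ denotes the limit $g_\infty$ for $(\mu,0)$. By Propositions \ref{prop:sequence} and \ref{prop:independence},
\begin{equation}\label{eq:omega}
\omega^n=e^{\Lambda_0}\mu,\qquad\int\tr_\omega(h+D\xi)=n\ \mbox{ for all smooth }\xi,\qquad\int_M\omega^2\wedge h^{n-2}<\infty.
\end{equation}
The last statement follows from Fatou's lemma and \eqref{eq:volume}, applied to the metrics $\frac12(g+h)$.

\begin{proposition}\label{prop:rho}
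There are a current $S$, which is the weak limit of a maximizing sequence in $\A$ for $(\mu,0)$, and a function $\rho\in L^1$ such that
$$S+i\del\delbar\rho\geq h/n.$$
\end{proposition}
\begin{proof}
Let $\mathcal S$ be the set of weak limits of such sequences. It is convex by concavity of $\M$, and weakly compact by \eqref{eq:mass}.

Let $\gamma$ be a positive $(n-1,n-1)$-form with $\del\delbar\gamma=0$ and $\int_M\gamma\wedge h=1$. Such forms exist by Gauduchon's theorem \cite{Gau}. Take $\mu'=\gamma\wedge h$, and let $\omega'$ be the limit for $(\mu',0)$. Since $h\leq(\tr_{\omega'}h)\,\omega'$, Jensen's inequality and \eqref{eq:omega} for $\mu'$ give
$$\int_M\gamma\wedge\omega'\geq\int_M\frac{\mu'}{\tr_{\omega'}h}\geq\Big(\int_M\tr_{\omega'}h\ \mu'\Big)^{-1}=\frac1n.$$
By Fatou's lemma, $\Lambda(\mu',-t\gamma)\geq\Lambda_0+t/n$ for $t>0$. By Proposition \ref{prop:independence}, $\Lambda(\mu,-t\gamma)\geq\Lambda_0+t/n-o(t)$. So there are $g_t\in\A$ with
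$$\int\log\frac{g_t^n}{\mu}+t\int_M\gamma\wedge g_t\geq\Lambda_0+\frac tn-o(t).$$
As $t\to0$ they are maximizing for $(\mu,0)$, and $\liminf\int\gamma\wedge g_t\geq1/n$. Thus for each $\gamma$ some $S\in\mathcal S$ has $\int\gamma\wedge S\geq1/n$. By the minimax theorem, one $S\in\mathcal S$ works for all $\gamma$.

The rest is Lamari's argument \cite{Lam}. The current $S-h/n$ is a positive functional on the space of smooth $\del\delbar$-closed real $(n-1,n-1)$-forms. This space meets the interior of the positive cone, so by Hahn--Banach the functional extends to a positive current $S^*$. The operator $\del\delbar$ on $(n-1,n-1)$-forms has closed range, because its range contains that of an elliptic operator. Hence $S^*-(S-h/n)=i\del\delbar\rho$ for a real distribution $\rho$. Since $\Delta_h\rho$ is a measure, $\rho\in L^1$.
\end{proof}

\section{K\"ahler currents}\label{sec:currents}

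We do not know at this point that $S$ is closed. We will show that $\omega$ is closed and that it can replace $S$ in Proposition \ref{prop:rho}. We start with a smoothing lemma, proved in the Appendix.

\begin{lemma}\label{lem:heat}
There are linear smoothing operators $P_t$, $0<t\leq1$, on real $(1,1)$-currents, with the following properties.
\begin{enumerate}
\item If $S$ has measure coefficients, $P_tS$ is bounded in $L^1$ and tends in measure to the absolutely continuous part $S_{ac}$ as $t\to0$. Also $P_th\to h$ uniformly.
\item $P_t(i\del\delbar\rho)=i\del\delbar\rho_t$, where $\rho_t=e^{t\Delta_h}\rho$.
\item If $S$ is a weak limit of elements of $\A$, then $P_tS$ is a uniform limit of forms $h+D\xi$.
\item If $S\geq0$ and $\del\delbar S=0$, then $P_tS\geq-\nu_th$, where $0\leq\nu_t\leq C$ and $\nu_t\to0$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:smooth rho}
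For $\rho$ as in Proposition \ref{prop:rho}, there are functions $e_t\geq0$ tending to zero in $L^1$ such that
\begin{equation}\label{eq:rho t}
i\del\delbar\rho_t\geq h/n-(1+e_t)\,\omega.
\end{equation}
\end{lemma}
\begin{proof}
The forms $S_t=P_tS+\nu_th$ are semipositive. They converge in measure to $S_{ac}$, and $S_{ac}\geq\omega$ by Fatou's lemma. By \eqref{eq:omega} and dominated convergence,
$$\int\tr_\omega S_t=n+\int\nu_t\tr_\omega h\longrightarrow n.$$
Hence $S_{ac}=\omega$ and $\tr_\omega S_t\to n$ in $L^1$. It follows that $|S_t-\omega|_\omega\to0$ in $L^1$.

The current $S^*=S+i\del\delbar\rho-h/n$ is positive and $\del\delbar$-closed. So
$$i\del\delbar\rho_t=P_tS^*+\tfrac1nP_th-P_tS\geq\tfrac1nh-(\nu_t^*+o(1))\,h-S_t.$$
To conclude, use $h\leq(\tr_\omega h)\,\omega$ and dominated convergence again.
\end{proof}

\subsection{A pointwise bound}

We use Serre's inequality \cite[Theorem 2.3]{Ser} in the following form. If $\Sigma$ is a bounded, compactly supported $W^{1,1}$ field of positive semidefinite symmetric matrices on $\mathbb R^d$, then
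\begin{equation}\label{eq:serre}
\int(\det\Sigma)^{\frac1{d-1}}\,dx\leq c_d\Big(\int|\mathrm{Div}\,\Sigma|\,dx\Big)^{\frac d{d-1}}.
\end{equation}
Let $v=\log w_-(\omega)$.

\begin{lemma}\label{lem:tsuji}
There is $A>0$ such that $v+A\rho$ is essentially bounded above.
\end{lemma}
\begin{proof}
Take the sequence of Proposition \ref{prop:sequence} for $\gamma=0$. Then $\|E\|$, $\|T\|$, $\|\alpha_0\|$ and $\int|\del u||E|$ tend to zero. By \eqref{eq:bochner} and \eqref{eq:U}, uniformly over $\phi\in W^{1,2}$ with $0\leq\phi\leq1$,
$$\int\del u\cdot\del\phi\leq C_1\int\phi\,\tr_gh+o(1)(1+\|\del\phi\|).$$
Here we have absorbed the term $\phi|\alpha_0|\sqrt G$ into $\phi G$.

For fixed $t$, the norm $\|\del\rho_t\|$ is bounded in $j$, and $g_j^{-1}\to\omega^{-1}$ in $L^1$. So if $t=t_j\to0$ slowly enough, \eqref{eq:parts} and \eqref{eq:rho t} give, uniformly in $\phi$,
$$\int\del\rho_t\cdot\del\phi=\int\phi\,\del\rho_t\cdot E-\int\phi\,\Delta\rho_t\leq-\frac1n\int\phi\,\tr_gh+n\int\phi+o(1).$$
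Put $A=n(C_1+1)$ and $W_j=u_j+A\rho_{t_j}$. Then $W_j\to W=v+A\rho$ in measure. For $k\in\mathbb R$ and $0<\ell\leq1$, take $\phi=\min((W_j-k)_+/\ell,1)$. Adding the first inequality to $A$ times the second gives
\begin{equation}\label{eq:degiorgi}
\ell\|\del\phi\|^2+\int\phi\,\tr_gh\leq C\mu\{W_j>k\}+o(1).
\end{equation}

In each chart, apply \eqref{eq:serre} with $d=2n$ to the real symmetric tensor associated with $\vartheta_a^2\phi^2m\,g^{i\bar j}$. Its determinant is comparable to $(\vartheta_a\phi)^{4n}e^{-2f}$. By \eqref{eq:div}, its divergence is bounded by
$$C\big(\phi|\del\phi|+|E|\big)(\tr_gh)^{1/2}+C\phi\,\tr_gh.$$
By \eqref{eq:degiorgi}, the integral of this function is at most $C\ell^{-1/2}\mu\{W_j>k\}+o(1)$. Since $f_j\to\Lambda_0$ in measure, letting $j\to\infty$ shows that $y(k)=\mu\{W\geq k\}$ satisfies
$$y(k+2\ell)\leq C\ell^{-q/2}\,y(k)^q.$$
As $q>1$ and $y(k)\to0$ at infinity, De Giorgi's iteration with $\ell=2^{-1},2^{-2},\dots$ shows that $y(k)=0$ for large $k$.
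\end{proof}

Since $\omega^n=e^{\Lambda_0}\mu$, the function $v$ is bounded below, and $\omega$ is uniformly equivalent to $h$ on each set $\{v\leq L\}$. By Lemma \ref{lem:tsuji}, $\rho$ is bounded above. We normalize it so that $\rho\leq0$, and then $\rho_t\leq0$ by the maximum principle.

\subsection{Closedness}

\begin{lemma}\label{lem:local closed}
For $L\geq1$, the function $\psi=\chi_L(v)$ lies in $W^{1,2}$, and $d(\psi\omega)=d\psi\wedge\omega$.
\end{lemma}
\begin{proof}
With the same sequence $g_j$, let $\psi_j=\chi_L(u_j)\,\chi_1(|f_j-\Lambda_0|)$. On $\{\psi_j>0\}$ the metrics $g_j$ are uniformly equivalent to $h$. By Proposition \ref{prop:sequence}, $\psi_j$ is bounded in $W^{1,2}$ and converges in measure to $\psi$, and $\psi_j\,dg_j\to0$ in $L^2$.

Now pass to the limit in $d(\psi_jg_j)=d\psi_j\wedge g_j+\psi_j\,dg_j$. In the first term on the right we may truncate $g_j$ at a fixed large norm without changing the product. The truncations converge boundedly in measure, while $d\psi_j$ converges weakly in $L^2$.
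\end{proof}

\begin{proposition}\label{prop:current}
The current $\omega$ is closed, and $\omega+i\del\delbar\rho\geq h/n$.
\end{proposition}
\begin{proof}
For $R\geq1$, let $\varphi=(1+\rho/R)_+$ and $\varphi_t=(1+\rho_t/R)_+$. These functions take values in $[0,1]$, and
\begin{equation}\label{eq:square}
i\del\delbar(\varphi_t^2)=2i\del\varphi_t\wedge\delbar\varphi_t+\frac2R\,\varphi_t\,i\del\delbar\rho_t.
\end{equation}
The forms $i\del\delbar\rho_t$ are bounded in $L^1$. Integrating \eqref{eq:square} against a positive $\del\delbar$-closed $(n-1,n-1)$-form shows that $\varphi_t$ is bounded in $W^{1,2}$. So $\varphi_t\to\varphi$ weakly in $W^{1,2}$.

By Lemma \ref{lem:tsuji} we can choose $L$ so that $\psi=\chi_L(v)$ equals $1$ on $\{\varphi>0\}$. Then $d\psi=0$ almost everywhere on that set. Let $\Gamma$ be a bounded semipositive $(n-1,n-1)$-form which vanishes on $\{\psi=0\}$ and has $d\Gamma\in L^2$. Multiply \eqref{eq:square} by $\Gamma$, integrate by parts, use \eqref{eq:rho t} and let $t\to0$. By weak lower semicontinuity,
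\begin{equation}\label{eq:test}
\int_Mi\delbar(\varphi^2)\wedge\del\Gamma\geq2\int_Mi\del\varphi\wedge\delbar\varphi\wedge\Gamma+\frac2R\int_M\varphi\,(h/n-\omega)\wedge\Gamma.
\end{equation}

First take $\Gamma=\psi\,\omega\wedge h^{n-2}$, which is allowed by Lemma \ref{lem:local closed}. Put
$$J=\int_Mi\del\varphi\wedge\delbar\varphi\wedge\omega\wedge h^{n-2}<\infty.$$
Diagonalizing $\omega$ with respect to $h$, we see that
$$|d\varphi\wedge\omega|_h^2\,h^n\leq C\,(\tr_h\omega)\ i\del\varphi\wedge\delbar\varphi\wedge\omega\wedge h^{n-2}.$$
So for every measurable set $Y$,
\begin{equation}\label{eq:flux}
\int_Y|d\varphi\wedge\omega|_h\leq C\sqrt J\,\Big(\int_Y\tr_h\omega\Big)^{1/2}.
\end{equation}
On $\{\varphi>0\}$ we have $\del\Gamma=\omega\wedge\del(h^{n-2})$. Thus \eqref{eq:test}, \eqref{eq:flux} and \eqref{eq:omega} give $2J\leq C\sqrt J+C$. Hence $J$ is bounded independently of $R$.

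Let $\tilde\varphi=\min(2\varphi,1)$. Since $\tilde\varphi=\tilde\varphi\psi$, Lemma \ref{lem:local closed} gives $d(\tilde\varphi\,\omega)=d\tilde\varphi\wedge\omega$. This form vanishes outside $\{\rho\leq-R/2\}$. By \eqref{eq:flux}, its $L^1$-norm is at most
$$C\Big(\int_{\{\rho\leq-R/2\}}\tr_h\omega\Big)^{1/2},$$
which tends to zero as $R\to\infty$. As $\tilde\varphi\,\omega\to\omega$ in $L^1$, we conclude that $d\omega=0$.

Finally, take $\Gamma=\psi\Gamma_0$ in \eqref{eq:test}, with $\Gamma_0$ smooth and positive. This shows that, as currents,
$$i\del\delbar\Big(\frac R2(\varphi^2-1)\Big)\geq\varphi\,(h/n-\omega).$$
The function in brackets lies between $\rho$ and $0$, and it converges to $\rho$ as $R\to\infty$. Hence $i\del\delbar\rho\geq h/n-\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:criterion}]
By Proposition \ref{prop:current}, $\omega+i\del\delbar\rho$ is a K\"ahler current, that is, a closed $(1,1)$-current which dominates a Hermitian metric. Demailly and P\u aun \cite{DP} proved that a compact complex manifold with a K\"ahler current is bimeromorphic to a compact K\"ahler manifold. Chiose \cite{Ch1} proved that such a manifold is K\"ahler if it has an SKT metric. This applies to $M$.
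\end{proof}

\section{Consequences and examples}\label{sec:examples}

\begin{corollary}
A compact SKT manifold with $b_3=0$ or with $H^{2,1}_{\delbar}=0$ is K\"ahler. In particular, no complex structure on a compact manifold with $b_2=b_3=0$ admits an SKT metric.
\end{corollary}

This removes the hypothesis $H^{3,0}_{\delbar}=0$ from Cavalcanti's criterion, and it replaces ``symplectic'' by ``K\"ahler'' in the conclusion.

A generalized K\"ahler structure on $(M,H)$ consists of a metric which is SKT for two complex structures $I_\pm$, with torsions $\pm H$. So we also obtain the following.

\begin{corollary}
If a compact generalized K\"ahler manifold has $[H]=0$, then both $(M,I_+)$ and $(M,I_-)$ admit K\"ahler metrics.
\end{corollary}

A metric $g$ is {\it strongly Gauduchon} if $\del(g^{n-1})$ is $\delbar$-exact. Balanced manifolds and Hermitian symplectic manifolds both carry such metrics. One might therefore hope to replace conditions 4) and 5) of Theorem \ref{theo:main} by this weaker one, but that is not possible.

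\begin{example}
Consider the nilmanifold from the family in \cite{FPS} whose invariant $(1,0)$-forms satisfy
$$de^1=de^2=0,\qquad de^3=e^1\wedge e^2+e^1\wedge\bar e^1+\tfrac12e^2\wedge\bar e^2.$$
The metric $g=i\sum e^k\wedge\bar e^k$ is SKT. The form $\del(g^2)$ is a multiple of $e^{123}\wedge\bar e^{12}=\pm\delbar(e^{123}\wedge\bar e^3)$, so $g$ is also strongly Gauduchon. The manifold is not K\"ahler, since it is a nilmanifold other than a torus.\hfill$\blacksquare$
\end{example}

\section{Appendix -- regularity and smoothing}

\begin{proof}[Proof of Lemma \ref{lem:regularity}]
In this proof, norms and $\nabla$ refer to a fixed Riemannian metric with volume form $\mu$. Write $-\M=\int\ell(Z)$, where $\ell$ is smooth and fibrewise convex on $\{g>0\}$.

We first extend $\ell$ and $w$ from the compact set $K=\{w\leq1\}$ to all 2-forms. Let $\mathsf j$ be the fibrewise Minkowski gauge of $K$. Let $\chi$ be a cutoff with compact support in $\{g>0\}$, equal to $1$ near $K$. Let $\varsigma$ be smooth and convex, zero on $(-\infty,1]$, positive on $(1,\infty)$ and affine at infinity. Replace $\ell$ and $w$ by
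$$\chi\ell+C\varsigma(\mathsf j^2)\qquad\mbox{and}\qquad\chi w+C\varsigma(\mathsf j^2).$$
For large $C$ these functions are fibrewise convex, and they are homogeneous of degree two at infinity up to a constant. Moreover $w$ is uniformly convex, $w\geq c(1+|Z|^2)$, and $\{w\leq1\}=K$.

Let $\Phi_k$ be smooth and convex, equal to $-\log(1-s)$ on $[0,1-1/k]$, and affine at infinity. Then $\Phi_k'\geq1$. The integrand $F_k=\ell+\Phi_k(w)$ is uniformly convex with bounded fibre Hessian. So $\int F_k$ has a minimizer $Z_k$ among exact $L^2$ forms. Difference quotients, applied to a $W^{1,2}$ primitive of $Z_k$, show that $Z_k\in W^{1,2}$. The form $Y=(F_k)_Z(Z_k)$ lies in $W^{1,2}$ and satisfies $d^*Y=0$.

Write $w_k=w(Z_k)$ and $\Phi'=\Phi_k'(w_k)$. Testing the equation with $Z'-Z_k$ and using convexity gives
\begin{equation}\label{eq:vi}
\int\ell(Z_k)+\int\Phi'\,(w_k-w(Z'))\leq\int\ell(Z').
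\end{equation}
Take $Z'=0$. Since $\max w(0)<1$, we get $\int\Phi'w_k\leq C$, and hence $\int\Phi'(1+|Z_k|^2)\leq C$, uniformly in $k$.

Since $dZ_k=0$ and $d^*Y=0$, the Weitzenb\"ock formula gives
$$\int\IP{\nabla Y,\nabla Z_k}\leq C\int|Y||Z_k|\leq C.$$
Denote by $w_x$ the horizontal derivative of $w$, evaluated at $Z_k$, so that $w_Z\nabla Z_k=dw_k-w_x$. The chain rule gives
$$\IP{\nabla Y,\nabla Z_k}\geq c\,\Phi'|\nabla Z_k|^2-C\Phi'(1+|Z_k|)|\nabla Z_k|+\Phi_k''(w_k)|dw_k|^2-\IP{d\Phi',w_x}.$$
We integrate the last term by parts and use $|d^*w_x|\leq C(1+|Z_k|)(1+|Z_k|+|\nabla Z_k|)$. This yields $\int\Phi'|\nabla Z_k|^2\leq C$, uniformly in $k$.

A subsequence converges weakly in $W^{1,2}$ and almost everywhere to an exact form $Z$. By Fatou's lemma and lower semicontinuity, $w(Z)<1$ almost everywhere and $(1+|\nabla Z|^2)/(1-w)$ is integrable. This proves that $g\in\A'$, and it proves part 1. Part 3 follows from \eqref{eq:vi} and Fatou's lemma.

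On $\{w_k<1-1/k\}$, the equation $d^*Y=0$ is the Euler--Lagrange equation of the integrand $\ell-\log(1-w)$. It is affine in $\nabla Z_k$, with coefficients smooth in $Z_k$. Multiply it by a cutoff function of $w_k$ supported in $\{w_k<1\}$ and pass to the weak limit. This shows that the equation holds for $Z$ almost everywhere. Since $\delta_\alpha\log(1-w)=-p\,\delta_\alpha u$, formulas \eqref{eq:parts} and \eqref{eq:U} identify it with $E-V-U(p)=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:heat}]
For a real $(1,1)$-form $S$, define the $(1,0)$-form
$$\Xi(S)_k=h^{i\bar j}(S_{k\bar j,i}-S_{i\bar j,k})+\tfrac12\del_k\tr_hS.$$
Let $\mathcal LS$ be $D\Xi(S)$ plus the contraction $h^{i\bar j}(S_{k\bar l,i\bar j}+S_{i\bar j,k\bar l}-S_{k\bar j,i\bar l}-S_{i\bar l,k\bar j})$ of $\del\delbar S$. Expanding,
\begin{equation}\label{eq:L}
(\mathcal LS)_{k\bar l}=h^{i\bar j}S_{k\bar l,i\bar j}+(\del_{\bar l}h^{i\bar j})S_{k\bar j,i}+(\del_kh^{i\bar j})S_{i\bar l,\bar j}+(\del_k\del_{\bar l}h^{i\bar j})S_{i\bar j}.
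\end{equation}
Put $P_t=e^{t\mathcal L}$. The operator $\mathcal L$ is elliptic with scalar principal symbol. So for $0<t\leq1$ the kernel of $P_t$ is smooth and is bounded by $Ct^{-n}e^{-d(x,y)^2/Ct}$ \cite[Chapter 9]{Fr}. Part 1 follows from this bound and Lebesgue's differentiation theorem. Part 2 follows from $\mathcal L(i\del\delbar\rho)=i\del\delbar\Delta_h\rho$.

For part 3 it suffices to treat $S=h+D\xi$ with $\xi$ smooth. Solve
$$\del_t\xi=\Xi(h+D\xi)+\tfrac12\del\big(h^{i\bar j}(\del_{\bar j}\xi_i-\del_i\overline{\xi_j})\big).$$
The principal part of the right side is $h^{i\bar j}\del_i\del_{\bar j}\xi$, so this linear system is parabolic. The last term is $\del$ of an imaginary function, so $D$ annihilates it. Hence $P_tS=h+D\xi(t)$.

For part 4, suppose first that $S\geq0$ is smooth and that $S(X,\bar X)=0$ at a point. Extend $X$ holomorphically so that $h^{a\bar j}\del_aX^i=(\del_kh^{i\bar j})X^k$ at that point. By \eqref{eq:L}, at that point
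$$0\leq\Delta_h\big(S(X,\bar X)\big)\leq(\mathcal LS)(X,\bar X)+C_0(\tr_hS)|X|_h^2.$$
By the maximum principle for tensors, the semigroup generated by $\mathcal L_0=\mathcal L+C_0h\tr_h$ preserves positivity. Its kernel also has a Gaussian bound. Since $\mathcal L-\mathcal L_0$ has order zero, Duhamel's formula shows that for every positive current $S$,
$$P_tS\geq-\nu_th,\qquad\nu_t(x)=Ct^{1-n}\int_Me^{-d(x,y)^2/Ct}\,d|S|(y).$$
We have $\nu_t(x)=O(t)$ wherever the maximal function of $|S|$ is finite, which is almost everywhere. If $\del\delbar S=0$, then in coordinates the ratio $r^{2-2n}|S|(B(x,r))$ is increasing in $r$, by Skoda's monotonicity formula \cite{Sk}. So $|S|(B(x,r))\leq Cr^{2n-2}$ uniformly in $x$, and therefore $\nu_t\leq C$.
\end{proof}

\end{document}
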